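\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Highly twisted alternating knots, mutation, and the slice-ribbon conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

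\begin{abstract}
Suppose that an alternating knot diagram has $N$ twist regions, each consisting of a whole number of full twists, and that each of these numbers is at least $cN^2$, where $c$ is a universal constant. We show that if the knot is topologically slice, then it has a ribbon mutant. The planar graph underlying the diagram is arbitrary. As a consequence, the slice-ribbon conjecture holds for all such knots that are prime and have no essential Conway sphere.
\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ is \emph{topologically slice} if it bounds a locally flat disk in $D^4$, \emph{slice} if the disk can be taken smooth, and \emph{ribbon} if in addition the radius function on the disk has no local maxima. Fox's \emph{slice-ribbon conjecture} \cite{Fox} predicts that the last two notions agree. This article concerns the conjecture for alternating knots.

Most known cases follow a pattern set by Lisca \cite{Lisca07}, who settled $2$-bridge knots by applying Donaldson's theorem to double branched covers. The pattern has been carried over to families of pretzel and Montesinos knots \cite{GJ,Lec12,Lec15,Bryant}, and to closed $3$-braids \cite{Lisca17,Brejevs}, where one alternating family is left undecided. The exceptional $3$-stranded pretzel knots of \cite{Lec15} were recently treated in \cite{Saurabh}. Miller \cite{Miller} used Casson-Gordon signatures to obtain topological versions for $3$-stranded pretzel knots, including all alternating knots of genus one. Aceto, Kim, Park and Ray \cite{AKPR} proved the conjecture for $4$-stranded $2$-component pretzel links, using a $3$-fold cover where the double cover fails. In all of these results the diagrams are arborescent or are closed $3$-braids. For general alternating links, Greene and Owens \cite{GO} have a conjectural description of the double covers that bound rational balls, which they prove in an extremal case where the determinant is a power of four.

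We treat alternating knots modelled on arbitrary planar graphs. Call an alternating diagram \emph{even} if its crossings are divided into twist regions, with the region $e$ consisting of $n_e\geq1$ full twists. Every connected plane graph with a chosen spanning tree gives such knot diagrams: in the Tait graph, replace each tree edge by a path of even length and each other edge by an even number of parallel edges. By a \emph{mutant} we mean the result of finitely many Conway mutations.

\begin{thmx}\label{thm:main}
There is a constant $c$ with the following property. Let $K$ be a knot with an even alternating diagram having $N$ twist regions, each with at least $cN^2$ full twists. If $K$ is topologically slice, then $K$ has a ribbon mutant. If moreover $K$ is prime and has no essential Conway sphere, then $K$ is ribbon.
\end{thmx}

The last hypothesis holds, for instance, whenever the double branched cover of $K$ is hyperbolic.

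Theorem~\ref{thm:main} combines an obstruction with a construction, and a matrix condition connects the two. Untwisting every region of an even alternating knot diagram leaves a circle $U\subset S^2$. Record each region by a chord joining the two strands that were twisted, and let $\cI$ and $\cO$ be the sets of chords inside and outside $U$. Two chords \emph{interlace} if their endpoints, or \emph{feet}, alternate along $U$. Orient the chords, draw them all in a single disk bounded by $U$, and let $\langle e,f\rangle\in\{0,\pm1\}$ be the intersection number. Put
\[A=(\langle e,f\rangle)_{e\in\cI,\,f\in\cO}.\]
A chord that interlaces nothing can be untwisted, and two chords on the same side that interlace the same chords can be merged by flypes. These moves preserve the hypothesis of Theorem~\ref{thm:main}. We call the diagram \emph{reduced} if neither move applies.

\begin{definition}\label{def:matched}
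A reduced even alternating diagram is \emph{matched} if there is a bijection $\phi\colon\cI\to\cO$ with the following property. Use $\phi$ to index the columns of $A$ by $\cI$, and put $\Delta=\diag(n_e-n_{\phi e})$. Then there are diagonal matrices $E,E'$, with diagonal entries $\pm1$, such that
\begin{align}
EA+A^TE&=2A^T\Delta A,\label{eq:real}\\
E'A&=A^TE'.\label{eq:imag}
\end{align}
\end{definition}

Reorienting chords only changes $E$ and $E'$.

\begin{theorem}\label{thm:obstruction}
There is a constant $c$ such that every reduced even alternating diagram of a topologically slice knot, with $N$ twist regions and all $n_e\geq cN^2$, is matched.
\end{theorem}

\begin{theorem}\label{thm:ribbon}
A knot with a matched diagram has a ribbon mutant.
\end{theorem}

Mutation along an inessential Conway sphere does not change a prime knot, so these two results imply Theorem~\ref{thm:main}. For the prime knots in its last sentence, being topologically slice, slice, ribbon and matched are therefore all equivalent. We also classify these knots up to concordance, apart from orientation.

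\begin{corollary}\label{cor:concordance}
Let $K$ and $K'$ be prime knots without essential Conway spheres. Suppose that they have even alternating diagrams with at most $N$ twist regions, each with at least $4cN^2$ full twists. If $K$ and $K'$ are topologically concordant, then either both are ribbon or they are isotopic as unoriented knots.
\end{corollary}

As in \cite{AKPR}, we need to look beyond the double cover. Equations \eqref{eq:real} and \eqref{eq:imag} are the real and imaginary parts of one identity, which comes from the eigenvalue $t=i$ of the $4$-fold cover. We use the imaginary part to exclude diagrams with an antipodal symmetry. The Turk's head knots have a symmetry of this kind, and some of them are not slice even though all their prime power branched covers bound rational balls \cite{AMMMPS}.

The obstruction starts from the observation of Casson and Gordon \cite{CG78,CG86} that their signatures grow linearly under twisting. Their theorem is restricted to characters of prime power order, and we have no control over the primes that occur. We therefore work with long compact pieces of the infinite cyclic cover of a slice disk exterior. These have bounded Betti numbers by Milnor's finiteness theorem \cite{Milnor}, and on them we can approximate arbitrary characters by characters of prime order. The term of the signature that is linear in the twisting is continuous in the character, so a bound for it passes to the limit. M\"obius inversion and Fourier analysis then pair off the twist regions. For Theorem~\ref{thm:ribbon}, we realize the pairing by a rotation of a mutant diagram. We then find a Seifert surface that can be surgered to a disk along a symmetric union in the sense of Kinoshita and Terasaka \cite{KT}. That a ribbon link of this kind gives a ribbon disk is well known; see for example \cite{CD}.

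\begin{remark}
We do not prove the conjecture for all alternating knots. Both the size and the parity of the twist regions are used in the proof. Also, our obstruction takes the same value on mutant diagrams, so when $K$ has an essential Conway sphere we do not decide which of its mutants are slice.
\end{remark}

\section{A slicing obstruction and the proof of Theorem~\ref{thm:obstruction}}

Throughout this section $K$ has a reduced even alternating diagram with $N$ twist regions, and $M$ is the $0$-surgery on $K$. We begin with a surgery description of $M$.

Since the diagram is alternating, the inside and outside regions are twisted in opposite senses. Put $s_e=n_e$ for $e\in\cI$ and $s_e=-n_e$ for $e\in\cO$. After mirroring if necessary, $K$ is the image of $U$ under $-1/s_e$ surgery on the crossing circles $C_e$. Equivalently, we perform $0$-surgery on $C_e$ and $s_e$-surgery on a meridian $m_e$ of $C_e$. These curves have linking number zero with $U$. Thus $M$ is surgery on a link $\mathcal L=\bigcup_e (C_e\cup m_e)$ in $S^1\times S^2$ whose components are null-homologous.

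Write $S^3\setminus U=\mathring D^2\times\R/\Z$, with the inside and outside disks as the pages $0$ and $\frac12$. Let $h_e\in\{0,\frac12\}$ be the page of $e$, and let $e'$ be the chord $e$ shortened slightly. The lifts of $C_e$ to the infinite cyclic cover are the boundaries of the rectangles
\[e'\times[h_e+k+\varepsilon,\ h_e+k+1-\varepsilon],\qquad k\in\Z.\]
Rectangles coming from the same side of $U$ are disjoint. An outside curve meets two consecutive rectangles of each inside chord that it interlaces, with opposite signs. Hence, with suitable orientations, the equivariant linking matrix of $\mathcal L$ is
\[
\cS=\begin{pmatrix}\Lambda&\Id\\ \Id&S\end{pmatrix},\quad\text{where}\quad
\Lambda=\begin{pmatrix}0&(1-t)A\\(1-t^{-1})A^T&0\end{pmatrix},\quad S=\diag(s_e).
\]
The matrix $\cS$ presents the Alexander module $H=H_1(M;\Z[t^{\pm1}])$, and $\cS^{-1}$ presents the Blanchfield pairing up to sign \cite[Section~2]{BF}. Let $x_e\in H$ be the meridian of the chosen lift of $m_e$. The $x_e$ generate $H$. On them the pairing is given by the lower right block $\ell(t)$ of $\cS^{-1}$. Explicitly, $v=\ell z$ is determined by
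\begin{equation}\label{eq:uv}
v=-\Lambda u,\qquad u+Sv=z.
\end{equation}
We write $v=(v_+,v_-)$ for the parts of a vector indexed by $\cI$ and by $\cO$.

\begin{lemma}\label{lem:definite}
Let $|\omega|=1$. Then $\cS(\omega)$ is invertible and $\|\ell(\omega)\|\leq1/\min_e n_e$. If $z$ is supported on $\cI$ or on $\cO$, and $z^*\ell(\omega)z=0$, then $\Lambda(\omega)z=0$.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:uv} holds at $t=\omega$. The first equation shows that $u_+^*v_+$ and $u_-^*v_-$ are complex conjugates. The second then gives
\[\operatorname{Re}(z_+^*v_+-z_-^*v_-)=\sum_e n_e|v_e|^2.\]
So $\|v\|\leq\|z\|/\min_e n_e$. In particular $z=0$ forces $v=0$ and $u=0$, which proves invertibility. If $z$ is supported on one side and $z^*v=0$, then $v=0$. Hence $u=z$ and $\Lambda(\omega)z=0$.
\end{proof}

For a compact oriented topological $4$-manifold $X$ and a character $\chi\colon H_1(X)\to\Q/\Z$, the Casson-Gordon invariant of the boundary is $\sigma(\partial X,\chi)=\sign^\chi X-\sign X$. Let $\beta$ be the continuous function on $\R/\Z$ with $\beta(\theta)=\theta(1-\theta)$ for $0\leq\theta\leq1$.

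\begin{lemma}\label{lem:surgery}
Let $Y$ be integral surgery on a link $J\subset S^3$ with $\nu$ components, meridians $\mu_j$ and linking matrix $(a_{jk})$. Suppose that $J$ has a diagram with $\kappa$ crossings. If $p$ is prime and $\chi\colon H_1(Y)\to\frac1p\Z/\Z$, then
\[\Big|\sigma(Y,\chi)-2\sum_j a_{jj}\,\beta(\chi(\mu_j))\Big|\leq5(\kappa+\nu).\]
\end{lemma}

\begin{proof}
First suppose that $\chi(\mu_j)=\theta_j\in(0,1)$ for every $j$. Cimasoni and Florens \cite[Theorem~6.7]{CF} show that
\[\sigma(Y,\chi)=\sigma_J(e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_\nu})-\sum_{j<k}a_{jk}-\sign(a_{jk})+2\sum_{j,k}(1-\theta_j)\theta_k\,a_{jk},\]
where $\sigma_J$ is the colored signature. A crossing change alters $\sigma_J$ by at most $2$ \cite[Section~5]{CF}, so $|\sigma_J|\leq2\kappa$. Since $\sum_{j<k}|a_{jk}|\leq\kappa/2$, the error is at most $5\kappa+\nu$.

In general, let $Y'$ be surgery on the components with $\chi(\mu_j)\neq0$. The character extends over the trace of the remaining surgeries, which is a cobordism from $Y'$ to $Y$. Each of its $2$-handles changes the twisted and the ordinary signature by at most $1$. Since $\beta(0)=0$, the bound follows.
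\end{proof}

Now suppose that $K$ is topologically slice. Let $W$ be the exterior of a slice disk, so that $\partial W=M$, and let $\widetilde W$ be its infinite cyclic cover. Put
\[P=\ker\big(H\to H_1(\widetilde W;\Q)\big).\]
In the next statement there is no restriction on the order of $\chi$.

\begin{proposition}\label{prop:bound}
There is a universal constant $c_0$ such that, for every homomorphism $\chi\colon H/P\to\R/\Z$,
\[\limsup_{L\to\infty}\ \frac1L\,\Big|\sum_{k=0}^{L-1}\sum_e s_e\,\beta(\chi(t^kx_e))\Big|\leq c_0N^2.\]
\end{proposition}

\begin{proof}
We write $O(1)$ for quantities bounded independently of $L$ and of the character. The bounds may depend on $K$ and $W$.

Tube a sphere in $S^1\times S^2$ to obtain a connected surface $\Sigma$ disjoint from $\mathcal L$. In $M$ it is dual to a generator of $H^1(M)$. By topological transversality \cite[Chapter~9]{FQ}, it bounds a connected bicollared $3$-manifold $V\subset W$ dual to a generator of $H^1(W)$. Let $X_L\subset\widetilde W$ be the compact piece between the lifts $V_0$ and $V_L$. Since $W$ is a homology circle, $H_*(\widetilde W;\Q)$ is finite dimensional \cite{Milnor}. The Mayer-Vietoris sequence gives
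\begin{equation}\label{eq:betti}
b_2(X_L)\leq\dim H_2(\widetilde W;\Q)+2b_2(V)=O(1).
\end{equation}

Next we describe $\partial X_L$. The lifts $\Sigma_0,\Sigma_L\subset\R\times S^2\subset S^3$ cut $S^3$ into three pieces, and the two outer pieces do not depend on $L$. Each of them can be turned into $\pm V$ by integral surgery on a fixed link in its interior. Hence $\partial X_L$ is surgery on a link $J_L\subset S^3$ made of these two fixed links and $L$ consecutive lifts of each component of $\mathcal L$. Project in a generic direction transverse to the $\R$ factor. Each lift of $C_e$ is a quadrilateral of height less than one, so it crosses at most $4N$ others, at most $16$ times each. Each lift of $m_e$ adds two crossings, and the fixed links account for $O(1)$ crossings. Thus the numbers of crossings and components of $J_L$ add up to at most $c_1N^2L+O(1)$, with $c_1$ universal.

Since $\R/\Z$ is divisible, $\chi$ extends from $H/P$ to $H_1(\widetilde W;\Q)$. Fix $L$. The resulting character of $H_1(X_L)$ vanishes on torsion. It is therefore a limit, as the prime $p$ tends to infinity, of characters $\chi_p$ with values in $\frac1p\Z/\Z$. The $\chi_p$-twisted chain complex of $X_L$ is defined over $\Z[\zeta_p]$, and modulo $1-\zeta_p$ it reduces to the chain complex with $\mathbb F_p$ coefficients. So the twisted second Betti number is at most $\dim H_2(X_L;\mathbb F_p)$, which equals $b_2(X_L)$ for large $p$. By \eqref{eq:betti}, $\sigma(\partial X_L,\chi_p)=O(1)$.

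Apply Lemma~\ref{lem:surgery} to $J_L$ and $\chi_p$. The lifts of $C_e$ have framing $0$, and the fixed links contribute $O(1)$. The lifts of $m_e$ have framing $s_e$ and meridians $t^kx_e$, where $k$ runs over an interval differing from $[0,L)$ by $O(1)$. Let $p\to\infty$. Since $\beta$ is continuous, we obtain
\[2\,\Big|\sum_{k=0}^{L-1}\sum_e s_e\,\beta(\chi(t^kx_e))\Big|\leq5c_1N^2L+O(1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Take $c=130c_0+3$. Consider
\[Q=H/\big(P+(t^4-1)H\big),\]
which is finite by Lemma~\ref{lem:definite}. Call a vector $r$ with entries in $\Z[t^{\pm1}]$ a \emph{relation} if $\sum_e r_ex_e=0$ in $Q$.

\emph{Step 1: short relations are orthogonal.} The rational Blanchfield pairing vanishes on $P$ \cite[Theorem~4.4]{COT}. Since $\det\cS(1)=\pm1$, Gauss's lemma shows that the integral pairing vanishes on $P$ as well. A relation is congruent modulo $t^4-1$ to a vector representing an element of $P$. Therefore $r(i)^*\ell(i)\,r'(i)\in\Z[i]$ for any two relations $r,r'$. By Lemma~\ref{lem:definite} and the inequality $n_e\geq3$,
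\begin{equation}\label{eq:short}
r(i)^*\ell(i)\,r'(i)=0\quad\text{whenever }\|r(i)\|,\|r'(i)\|\leq\sqrt2.
\end{equation}
The diagram is reduced, so $A$ has no zero row or column, and no two rows or two columns are proportional. The last part of Lemma~\ref{lem:definite} now shows that, in $Q$,
\begin{itemize}
\item[(a)] $x_e\neq0$ for every $e$;
\item[(b)] $x_e\neq\pm t^kx_f$ whenever $e\neq f$ lie on the same side of $U$.
\end{itemize}

\emph{Step 2: the twist regions pair off.} For a character $\chi$ of $Q$, put
\[\Phi(\chi)=\sum_{k=0}^3\sum_e s_e\,\beta(\chi(t^kx_e)).\]
Proposition~\ref{prop:bound} gives $|\Phi(\chi)|\leq4c_0N^2$. The Fourier series of $\beta$ and its M\"obius inverse are
\[\beta(\theta)=\sum_{j\geq1}\frac{1-\cos2\pi j\theta}{\pi^2j^2},\qquad 1-\cos2\pi\theta=\pi^2\sum_{d\geq1}\frac{\mu(d)}{d^2}\,\beta(d\theta).\]
Applying the bound on $\Phi$ to all the multiples $d\chi$, we get
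\[\Big|\sum_{k=0}^3\sum_f s_f\big(1-\cos2\pi\chi(t^kx_f)\big)\Big|\leq\frac{\pi^4}{6}\cdot4c_0N^2\leq65c_0N^2.\]
Fix $e$, multiply the sum by $\cos2\pi\chi(x_e)$, and average over all $\chi$. By (a), the constant terms average to zero. Orthogonality of characters gives
\[\Big|\sum_f s_fw_f\Big|\leq130c_0N^2<n_e,\]
where $w_f$ is the number of pairs $(k,\pm)$ with $0\leq k\leq3$ and $t^kx_f=\pm x_e$. We have $w_e\geq1$, and $s_f$ has the same sign as $s_e$ when $f$ lies on the same side. So $w_f>0$ for some $f$ on the opposite side, and this $f$ is unique by (b). We obtain a bijection $\phi\colon\cI\to\cO$ and relations
\[x_e=\epsilon_et^{k_e}x_{\phi e},\qquad\epsilon_e=\pm1.\]

\emph{Step 3: the matrix identity.} Identify $\cO$ with $\cI$ using $\phi$, and set $t=i$. Put $Z=\diag(\epsilon_ei^{k_e})$ and $B=(1-i)A$. The relations just found span the half-dimensional subspace $\mathcal R=\{(a,-Za)\}$. By \eqref{eq:short}, $\ell(i)$ maps $\mathcal R$ into $\mathcal R^\perp=\{(b,Zb)\}$.

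Solve \eqref{eq:uv} for $z=(a,-Za)$, and write $v=(b,Zb)$. The equations give
\[b=-Bu_-,\qquad Zb=-B^*u_+,\qquad u_++Z^*u_-=-\Delta b.\]
Eliminating $b$ and $u_+$ yields
\[(ZB+B^*Z^*-B^*\Delta B)\,u_-=0.\]
If $u_-=0$, then $b=0$ and $u_+=0$, so $z=0$. Thus $a\mapsto u_-$ is injective, and hence bijective. It follows that
\[ZB+B^*Z^*=B^*\Delta B=2A^T\Delta A.\]
The diagonal entries of $(1-i)Z$ are of the form $\pm1\pm i$. Write $(1-i)Z=E+iE'$. The real and imaginary parts of the last identity are then \eqref{eq:real} and \eqref{eq:imag}.
\end{proof}

\section{Proof of Theorem~\ref{thm:ribbon}}

Let $K$ have a matched diagram. In Section~\ref{sub:symmetric} we reduce to the case where the diagram has a rotational symmetry inducing $\phi$. In Section~\ref{sub:bands} we redraw $K$ as the boundary of a disk with twisted bands, and in Section~\ref{sub:disk} we use this surface to build a ribbon disk.

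Let $\Gamma\subset S^2$ be the $4$-valent graph obtained by shrinking each twist region to a vertex. Color its faces black inside $U$ and white outside. Let $G$ be the plane graph whose vertices are the black faces and whose edges are the twist regions. Then $\cI$ is a spanning tree of $G$, and the cycle matroid of $G$ is represented by $(\Id\mid A)$. The Tait graph of the diagram is obtained from $G$ as described in the introduction.

Reduced alternating diagrams with $2$-isomorphic Tait graphs are mutants \cite[Section~4]{Greene}. So we may replace $G$ by any connected plane graph with the same cycle matroid, at the cost of passing to a mutant. Whitney flips preserve the oriented cycle space, so this only changes the signs of rows and columns of $A$. The diagram therefore stays matched.

We will use \eqref{eq:real} in the following form. Let $w$ be a real function on the white faces. For $f\in\cO$ let $\eta_f$ be the jump of $w$ across the chord $f$. For $e\in\cI$ let $\xi_e$ be the difference of the values of $w$ at the two feet of $e$. With suitable signs, $\xi=A\eta$, and $\eta$ can be arbitrary. Thus \eqref{eq:real} says that, for all $w$,
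\begin{equation}\label{eq:quadratic}
\sum_{e\in\cI}E_e\,\xi_e\,\eta_{\phi e}=\sum_{e\in\cI}\Delta_e\,\xi_e^2.
\end{equation}
Since the diagram is reduced, each inside chord has its feet on two distinct white faces, and different chords give different pairs of faces. In particular the quadratic forms $\xi_e^2$ are linearly independent.

\subsection{Construction of a symmetric mutant}\label{sub:symmetric}

Extend $\phi$ to an involution of $\cI\cup\cO$. By \eqref{eq:imag} we have $|A_{ef}|=|A_{fe}|$. So $\phi$ is an automorphism of the \emph{interlacement graph}, whose vertices are the chords and whose edges are the interlacing pairs. Reducing $A$ modulo $2$, we also see that $\phi$ is an isomorphism from the cycle matroid of $G$ to its dual.

The components $Y$ of the interlacement graph correspond to the blocks of $G$, and $K$ is the connected sum of the associated knots $K_Y$.

\begin{lemma}\label{lem:components}
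If $\phi Y=Y$, then the diagram of $K_Y$ is matched. Otherwise $K_{\phi Y}$ is a mutant of the mirror image of $K_Y$.
\end{lemma}

\begin{proof}
The first claim follows by restricting \eqref{eq:real} and \eqref{eq:imag}. Suppose that $\phi Y\neq Y$, and take $\eta$ supported on $Y$. Then $\xi$ is also supported on $Y$, so the left side of \eqref{eq:quadratic} vanishes. The diagram of $K_Y$ is reduced, so its forms $\xi_e^2$ are independent. Hence $\Delta_e=0$ for $e\in Y\cap\cI$. The same applies to $\phi Y$, so $n_e=n_{\phi e}$ for all $e\in Y$. The Tait graph of $K_{\phi Y}$ is therefore $2$-isomorphic to the dual of the Tait graph of $K_Y$.
\end{proof}

Reversing a connected summand is a mutation, and $K_Y\#-K_Y$ is ribbon. So it suffices to prove Theorem~\ref{thm:ribbon} when the interlacement graph is connected, and we assume this from now on.

\begin{lemma}\label{lem:rotation}
After passing to a mutant, there is an orientation-preserving involution $\tau$ of $S^2$ that preserves $\Gamma$, exchanges the two colors, and induces $\phi$ on the vertices.
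\end{lemma}

\begin{proof}
We first construct $\tau$ without regard to orientation. This is clear if $N=2$. Otherwise we use the Cunningham-Edmonds theorem \cite[Theorem~8.3.10]{Oxley}. It says that the cycle matroid of $G$, being connected, is an iterated $2$-sum along a unique tree whose nodes are circuits, cocircuits and $3$-connected matroids, with no two circuits and no two cocircuits adjacent. The dual matroid has the dual decomposition. So $\phi$ acts on the tree, carrying each node to the dual of another node. In terms of $\Gamma$, a $2$-sum replaces a disk around a vertex by a planar graph with four ends.

Suppose that $\phi$ fixes no node. Then it reverses an edge of the tree. Realize one half of the tree by a $4$-valent graph in the northern hemisphere, with four equally spaced ends on the equator. Let $\tau$ be the rotation by $\pi$ that fixes two opposite ends, and fill the southern hemisphere with the image under $\tau$. This rotation exchanges the colors, so the southern graph realizes the dual matroid, which is the other half of the tree.

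Now suppose that $\phi$ fixes a node. A fixed node is self-dual, so it is the cycle matroid of a $3$-connected plane graph $G_0$. By Whitney's uniqueness theorems, the action of $\phi$ on this node is induced by an involution $\tau$ of $S^2$ that preserves the medial graph of $G_0$ and exchanges the colors.

We claim that $\tau$ fixes no vertex of this medial graph. If it fixes one, then it is a reflection, because a rotation by $\pi$ about a vertex preserves the colors. Its fixed circle avoids the open faces, so it is a cycle in the medial graph and contains at least two vertices. Since $\phi$ fixes no twist region, these vertices correspond to edges of the tree leading to other fixed nodes. So in the subtree of fixed nodes, no node has valence one. This subtree is therefore a single node, and the claim follows.

The branches of the tree at $G_0$ are now exchanged in pairs. For each pair, insert any planar realization of one branch, and use its image under $\tau$ for the other. This completes the construction of $\tau$.

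The involution $\tau$ exchanges the colors, and it exchanges $\cI$ and $\cO$. So it preserves $U$, exchanges the two sides of $U$, and takes the chord $e$ to the chord $\phi e$. Orient $\phi e$ as $\tau e$. Suppose that $\tau$ reverses the orientation of $S^2$. Then it preserves the orientation of $U$, and so
\[A_{ef}=\langle e,\tau f\rangle=\langle\tau e,f\rangle=-A_{fe}.\]
By \eqref{eq:imag}, $E'_e=-E'_f$ whenever $A_{ef}\neq0$. The set $\{e:E'_e=1\}\cup\{\phi f:E'_f=-1\}$ is then a union of components of the interlacement graph. It contains exactly half of the chords, which contradicts connectedness.
\end{proof}

Since $\tau$ reverses the orientation of $U$, the same computation now shows that $A$ is symmetric.

\subsection{A disk with bands}\label{sub:bands}

\begin{lemma}\label{lem:forest}
The linear forms $\xi_e$ with $\Delta_e\neq0$ are linearly independent.
\end{lemma}

\begin{proof}
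Suppose that $\Delta_e\neq0$, and let $R,R'$ be the white faces at the feet of $e$. The monomial $w(R)w(R')$ occurs on the right side of \eqref{eq:quadratic}, and hence also on the left. So, after possibly exchanging $R$ and $R'$, there is an inside chord $g$ with a foot on $R$ such that $\tau g$ borders $R'$. Then $g$ borders the black face $\tau R'$. Hence $R$ and $\tau R'$ share an edge of $\Gamma$, and so do $\tau R$ and $R'$.

If the forms are dependent, then chords with $\Delta_e\neq0$ join white faces $R_1,\dots,R_k$ in a cycle, where $k\geq3$. Place a point in each face $R_j$ and $\tau R_j$. Join $R_j$ to $R_{j+1}$ through the vertex of $\Gamma$ given by the cycle, and join $R_j$ to $\tau R_{j+1}$ across a common edge. Together with their images under $\tau$, these arcs can be chosen to form a $\tau$-invariant simple plane graph with $2k$ vertices and $4k$ edges.

If $k\geq4$, this graph has no triangles, so Euler's formula allows it at most $4k-4$ edges. If $k=3$, it is the octahedron, and it triangulates $S^2$. In that case $\tau$ sends each vertex to the opposite one, so it preserves no cell and has no fixed point. This is impossible for an orientation-preserving homeomorphism of $S^2$.
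\end{proof}

We next arrange that $A$ is invertible. By Lemma~\ref{lem:forest}, there is a set $T\subset\cI$ that contains every $e$ with $\Delta_e\neq0$ and indexes a basis of the row space of $A$. Since $A$ is symmetric, the principal submatrix $A_T$ is nonsingular.

For each $e\in\cI\setminus T$, add a small inside chord $g$ around one foot of $\phi e$, together with its image $\phi g=\tau g$. Put $n_g=n_{\phi g}=0$, so that the knot does not change. With suitable orientations, the new matrix is
\[\begin{pmatrix}A&J\\J^T&0\end{pmatrix},\]
where the columns of $J$ are the standard basis vectors indexed by $\cI\setminus T$. Its determinant is $\pm\det A_T\neq0$. The form $\xi_e$ is replaced by $\xi_e+\eta_{\phi g}$, and $\xi_g=\eta_{\phi e}$. Since $\Delta_e=\Delta_g=0$, the identity \eqref{eq:quadratic} still holds if we put $E_g=-E_e$. We keep the same notation for the enlarged diagram. We will not need it to be reduced.

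Now that $A$ is invertible, $\cO$ is also a spanning tree of $G$. Therefore smoothing every vertex of $\Gamma$ in the way opposite to $U$ gives a single circle $U^\circ$. The knot $K$ is obtained from $U^\circ$ by attaching a band with $n_e$ full twists along a chord $e^\circ$ for each twist region $e$. The bands for $\cI$ lie on the white side of $U^\circ$. The bands for $\cO$ lie on the black side and are twisted in the opposite sense.

The involution $\tau$ preserves $U^\circ$ and reverses its orientation. We identify $U^\circ$ with the unit circle so that $\tau$ acts as the reflection $\rho$ in the vertical axis. Draw the chords as straight segments in $D^2$, with their feet in general position subject to the symmetry. They are the chords $e^\circ$ and $\rho e^\circ$ for $e\in\cI$, and the matrix
\[A^\circ_{ef}=\langle e^\circ,\rho f^\circ\rangle\]
is symmetric.

Orient $e^\circ$ so that the jump of $w$ across it is $\xi_e$. The difference of the values of $w$ at the feet of $\rho f^\circ$ is $\pm\eta_{\phi f}$. Hence $\eta_{\phi f}=\pm\sum_eA^\circ_{ef}\xi_e$. Absorb these signs into $E$. Since $\xi$ is now arbitrary, \eqref{eq:quadratic} becomes $EA^\circ+A^\circ E=2\Delta$. In other words,
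\begin{equation}\label{eq:basket}
A^\circ_{ee}=E_e\Delta_e,\qquad\text{and}\qquad A^\circ_{ef}=0\ \text{ if } e\neq f\text{ and }E_e=E_f.
\end{equation}

\subsection{Construction of the ribbon disk}\label{sub:disk}

Consider the open book with binding $U^\circ$ and pages $D^2\times\{h\}$, for $h\in\R/\Z$. We may assume that the bands along the chords $e^\circ$ lie at height $\frac14$, and those along the chords $\rho e^\circ$ at height $\frac34$. Color the band along $e^\circ$ red if $E_e=1$ and blue otherwise. Give the band along $\rho e^\circ$ the other color.

Rotate all the blue bands about the binding through $\delta(\frac12-\varepsilon)$, where $\varepsilon>0$ is small and the sign $\delta=\pm1$ will be chosen below. No blue band reaches a page containing a red band, so this is an isotopy of $K$. Afterwards the heights of $e^\circ$ and $\rho e^\circ$ are both near $\frac14$ if $E_e=1$, and both near $\frac34$ if $E_e=-1$. In either case
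\begin{equation}\label{eq:height}
h(e^\circ)-h(\rho e^\circ)=\delta E_e\,\varepsilon.
\end{equation}

Let $F$ be the union of the page $h=0$ and the bands. It is a Seifert surface for $K$ of genus $m=|\cI|$. For $e\in\cI$, let $\gamma_e\subset F$ consist of the cores of the bands along $e^\circ$ and $\rho e^\circ$, together with the two horizontal segments in the page $h=0$ that join the feet of $e^\circ$ to their mirror images. The $\gamma_e$ are disjoint simple closed curves. They are homologically independent, since each band is used exactly once.

\begin{lemma}\label{lem:derivative}
The link $\gamma=\bigcup_e\gamma_e$ is ribbon. For one choice of $\delta$, the surface $F$ induces the zero framing on every component of $\gamma$.
\end{lemma}

\begin{proof}
Project $\gamma\subset D^2\times[0,1)$ to $D^2$. The projection is invariant under $\rho$. Each component is mapped to itself with its orientation reversed, and it traverses the axis perpendicularly at the midpoints of its two horizontal segments.

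There are three kinds of crossings. Where a chord crosses a horizontal segment, the chord is on top. Where a chord at height near $\frac34$ crosses one at height near $\frac14$, the former is on top. Both of these rules are invariant under $\rho$. Finally, by \eqref{eq:basket}, two chords of nearly equal height can cross only if they are $e^\circ$ and $\rho e^\circ$, and such a crossing lies on the axis. So this is a symmetric union diagram of a link in the sense of \cite[Section~2.2]{EL}. It is proved there that every such diagram represents a ribbon link.

To compute the framing, close up the core of each band by its chord in the page $h=0$. The self-linking number of the resulting curve is the signed number of full twists in the band. Up to a universal sign, the symmetrized Seifert pairing of two such curves is the intersection number of their chords times the sign of the difference of their heights. The class of $\gamma_e$ is the difference of the curves for $e^\circ$ and $\rho e^\circ$. By \eqref{eq:height} and \eqref{eq:basket}, its self-linking number is
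\[\epsilon_1(n_e-n_{\phi e})+\epsilon_2\,\delta E_eA^\circ_{ee}=(\epsilon_1+\epsilon_2\delta)\Delta_e,\]
where the signs $\epsilon_1,\epsilon_2$ do not depend on $e$ or $\delta$. Take $\delta=-\epsilon_1\epsilon_2$.
\end{proof}

Choose $\delta$ as in Lemma~\ref{lem:derivative}. The boundary $\gamma^+\cup\gamma^-$ of a regular neighborhood of $\gamma$ in $F$ then bounds parallel copies of ribbon disks for $\gamma$, so it is a ribbon link. The complement of this neighborhood in $F$ is a connected planar surface with boundary $K\cup\gamma^+\cup\gamma^-$. Hence $K$ is obtained from $\gamma^+\cup\gamma^-$ by fusing its $2m$ components with $2m-1$ bands, and $K$ is ribbon. This proves Theorem~\ref{thm:ribbon}, and with it Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:concordance}]
We may take both diagrams to be reduced. Their interlacement graphs are connected, since every component gives a nontrivial summand. The knot $K\#-K'$ has a reduced even alternating diagram with at most $2N$ twist regions, whose interlacement graph has these two components. By Theorem~\ref{thm:obstruction}, this diagram is matched.

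If $\phi$ preserves both components, then $K$ and $K'$ have ribbon mutants, by Lemma~\ref{lem:components} and Theorem~\ref{thm:ribbon}. Otherwise Lemma~\ref{lem:components} shows that $K'$ is a mutant of $K$. Since mutation changes neither knot, the result follows.
\end{proof}

\begin{remark}
Matched diagrams exist over $3$-connected graphs of arbitrarily large size. Choose disjoint chords $1^\circ,\dots,m^\circ$ that cross the axis with positive slope, so that only consecutive ones have overlapping ranges of vertical coordinate. Then, up to sign, $A^\circ$ is tridiagonal with all entries on the three diagonals equal to $1$. Equation \eqref{eq:basket} holds with $E_e=\Delta_e=(-1)^e$. If $m\not\equiv2\pmod3$, then $\det A^\circ=\pm1$, and reversing the change of smoothing in Section~\ref{sub:bands} gives a matched knot diagram with $A=\pm(A^\circ)^{-1}$. The chords $e^\circ$ and $\rho e^\circ$ interlace according to a ladder with $m$ rungs. For $m\geq3$ the ladder has no split, so $G$ is $3$-connected. No mutation is then needed in Lemma~\ref{lem:rotation}, and these knots are ribbon.
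\end{remark}

\end{document}
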